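\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\title[The telescope conjecture for the projective plane]{The telescope conjecture for the projective plane via stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{ThmA}{Theorem~A}
\newtheorem*{ThmB}{Theorem~B}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rk}{rk}
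\DeclareMathOperator{\Ph}{Ph}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{length}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\li{\varinjlim}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\e{\varepsilon}\def\p{\phi}
\def\A{{\mathcal A}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}
\def\O{{\mathcal O}}\def\P{{\mathcal P}}\def\T{{\mathcal T}}
\def\U{{\mathcal U}}\def\V{{\mathcal V}}\def\X{{\mathcal X}}\def\Y{{\mathcal Y}}
\def\J{{\mathfrak J}}\def\bfD{{\mathbf D}}
\def\bbH{{\mathbb H}}\def\bbP{{\mathbb P}}\def\bbR{{\mathbb R}}\def\bbZ{{\mathbb Z}}

\begin{document}

\begin{abstract}
Every smashing subcategory of the derived category of the projective plane is shown to be generated by perfect complexes. No compatibility with the tensor product is assumed. Thus the telescope conjecture holds for the Beilinson algebra, a wild algebra of global dimension $2$. The proof also describes the thick subcategories of the bounded derived category: each proper one is generated by an abelian category of torsion sheaves, or by orthogonal bricks in the heart of a Bridgeland stability condition.
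\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to establish the telescope conjecture for the derived category of the projective plane. The method is to study how the two halves of an orthogonal pair are placed with respect to Bridgeland stability conditions.

\smallskip
A localizing subcategory of a compactly generated triangulated category is \emph{smashing} if it is the kernel of a coproduct preserving localization functor. The telescope conjecture asks whether all such subcategories are generated by compact objects. Our main result is proved in \S\ref{se:tel}:

\begin{ThmA}
Let $k$ be a field. Every smashing subcategory of $\bfD(\Qcoh\bbP^2_k)$ is generated by perfect complexes. Equivalently, the telescope conjecture holds for $\bfD(\Mod A)$, where $A=\End(\O\oplus\O(1)\oplus\O(2))$ is the Beilinson algebra.
\end{ThmA}

There are two classical sources of positive results. One is commutativity: Neeman treated commutative noetherian rings \cite{N}, and his theorem extends to those smashing subcategories on a noetherian scheme which are tensor ideals \cite{BF}. The other is homological dimension one: Krause and \v{S}\v{t}ov\'i\v{c}ek proved the conjecture for hereditary rings \cite{KS}, and this covers the projective line \cite{KSt}. Antieau observed in \cite{An} that the line was then the only non-affine variety for which the conjecture without tensor hypothesis was known.

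Neither source applies to the plane. Already the subcategory generated by $\O$ is not a tensor ideal. Also, there is no derived equivalence with a hereditary category, since a skyscraper sheaf is indecomposable and has self-extensions of degree $2$. Nor can one expect a formal argument. The conjecture fails for rings \cite{Ke}, even in global dimension $2$ \cite[\S7]{KS}, and for the stable homotopy category \cite{BHLS}. A smooth and proper counterexample is announced in \cite{F}.

\smallskip
The argument in \cite{KS} starts from the fact that localizing subcategories over a hereditary ring are closed under taking cohomology. This is false on the plane. We show that it becomes true for smashing subcategories once the t-structure is allowed to depend on the subcategory. For subcategories generated by perfect complexes, this gives the following structure theorem.

\begin{ThmB}
Let $k$ be algebraically closed and let $\X$ be a proper thick subcategory of $\bfD^b(\coh\bbP^2_k)$.
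\begin{enumerate}
\item If all objects in $\X$ have torsion cohomology sheaves, then the standard t-structure restricts to $\X$.
\item Otherwise there are a Bridgeland stability condition $(Z,\P)$ and real numbers $a<b<a+1$ such that the t-structure with heart $\P(a,a+1]$ restricts to $\X$, and the restricted heart lies in $\P(a,b]$. It is a length category. In particular, $\X$ is generated by pairwise Hom-orthogonal bricks in $\P(a,b]$.
\end{enumerate}
\end{ThmB}

The closest earlier results are those of Elagin and Lunts, who described the finitely generated thick subcategories on curves \cite{EL}, and of Pirozhkov, who classified the admissible subcategories on the plane \cite{P}. Theorem~B requires neither finite generation nor adjoints.

\smallskip
Here is an outline of the proof. Let $\C$ be a proper smashing subcategory and $\Y=\C^\perp$. If $\C$ consists of torsion complexes, we use infinitesimal translations of the plane; see \S\ref{se:tors}. Otherwise we find a stability condition for which the phases occurring in $\C$ are disjoint from those occurring in $\Y$, after twisting the latter by half the anticanonical class; see \S\ref{se:ext} and \S\ref{se:point}. The two sets of phases then form alternating arcs on the circle $\bbR/\bbZ$. Varying the stability condition, we show in \S\ref{se:arcs} that there is only one arc of each kind. It follows that $\C$ is closed under truncation, and compact generators are obtained by taking images in the heart.

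Several tools have known antecedents. The description of smashing subcategories by ideals of morphisms is due to Krause \cite{Kr}. Lemma~\ref{le:mukai} is a version for morphisms of a lemma of Mukai \cite{Mu}, which is a standard tool for exceptional objects on del Pezzo surfaces \cite{KO}. For bounded coherent complexes, the bounds and monotonicity properties of phases in \S\ref{se:ext} are close to results in \cite{LZ,Li}. The strip in \S\ref{se:stab} is a model of the geometric part of Li's space of reduced stability conditions \cite{Li}.

\section{Smashing subcategories and t-structures}\label{se:smash}

Until \S\ref{se:tel} the field $k$ is algebraically closed. Set
$$\T=\bfD(\Qcoh\bbP^2)\quad\text{and}\quad\D=\bfD^b(\coh\bbP^2).$$
Filtered colimits are taken in the usual enhancement, so that $\T=\Ind\D$ and $\D$ consists of the compact objects. A bounded t-structure on $\D$ with heart $\A$ extends to a t-structure on $\T$ with heart $\Ind\A$, and its truncation functors preserve filtered colimits; see \cite[Proposition~2.13]{AGH}.

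Fix a smashing subcategory $\C=\Ker L$ and put $\Y=\C^\perp$. For a morphism $f$ in $\D$ the following are equivalent: $Lf=0$; $f$ factors through an object of $\C$; $\Hom(f,Y)=0$ for all $Y\in\Y$. These morphisms form an ideal $\J$.

\begin{defn}
A class $\U$ of objects in $\T$ is \emph{tight} if each morphism $X\to U$ with $X\in\D$ and $U\in\U$ factors as $X\to U'\to X'\to U$ with $U'\in\U$ and $X'\in\D$.
\end{defn}

\begin{lem}[cf.\ \cite{Kr}]\label{le:tight}
A filtered colimit $\li X_i$ of compact objects lies in $\C$ if and only if for each $i$ some transition morphism $X_i\to X_j$ lies in $\J$. The class $\C$ is tight, and each morphism in $\J$ is a composite of two morphisms in $\J$.
\end{lem}
\begin{proof}
The first assertion holds because $L(\li X_i)=\li LX_i$ and each $LX_i$ is compact in $\Y$. It implies tightness. For the last assertion, write $f\in\J$ as $X\to C\to X'$ and apply tightness to $X\to C$.
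\end{proof}

The next criterion replaces the hereditary hypothesis.

\begin{prop}\label{pr:crit}
Fix a bounded t-structure on $\D$ with heart $\A$. Suppose that $\C$ is closed under truncation, and that each morphism in $\C\cap\Ind\A$ which factors through a compact object has its image in $\A$. Then $\C$ is generated by $\C\cap\A$.
\end{prop}
\begin{proof}
Let $\C_0$ be the localizing subcategory generated by $\C\cap\A$. The category $\C\cap\Ind\A$ is closed under kernels and cokernels. Let $C$ be one of its objects. Any morphism $X\to C$ with $X\in\A$ factors as $X\to C'\to X'\to C$ by tightness. The image of $H^0C'\to C$ belongs to $\C\cap\A$ and contains the image of $X$. Thus $C$ is a directed union of objects from $\C\cap\A$. It follows that $\C_0$ contains all bounded objects of $\C$.

A morphism in $\J$ factors through an object of $\C$, and hence through a bounded truncation of that object. By tightness, all morphisms from compact objects to objects of $\C$ factor through $\C_0$. Therefore $\C\cap\C_0^\perp=0$, and $\C=\C_0$.
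\end{proof}

We also record the version of Mukai's lemma that we need.

\begin{lem}\label{le:mukai}
Let $(f_1,f,f_2)$ be a morphism from an exact triangle $X_1\to X\to X_2\to$ to an exact triangle $X_1'\to X'\to X_2'\to$, and let $V_1\to V\to V_2\to$ be a third exact triangle. Suppose that
$$\Hom(f,V[1])=0,\qquad \Hom(X_1,V_2)=0,\qquad \Hom(X_2',V_1[2])=0.$$
Then $\Hom(f_i,V_i[1])=0$ for $i=1,2$.
\end{lem}
\begin{proof}
A morphism $g\colon X_1'\to V_1[1]$ extends to $X'$ by the third condition. So $gf_1$ becomes zero in $V[1]$ by the first, and $gf_1=0$ by the second. The case $i=2$ is dual.
\end{proof}

\section{Torsion complexes}\label{se:tors}

We call $\C$ \emph{torsion} if all its objects vanish at the generic point. This case can be settled directly.

\begin{prop}\label{pr:tors}
If $\C$ is torsion, then it is closed under the standard truncation functors.
\end{prop}

The proof uses a construction that returns in \S\ref{se:point}. Given a finite set $\Sigma$ of closed points and a closed point $o\notin\Sigma$, choose coordinates with $o=(0:1:0)$ and $x_0\neq0$ on $\Sigma$. The additive group $\operatorname{Spec}k[u]$ acts by
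$$\rho\big(u,(x_0:x_1:x_2)\big)=(x_0:x_1+ux_0:x_2).$$
The orbit closure of each point of $\Sigma$ is a line through $o$. For a $k[u]$-module $R$ and a sheaf $M$ set
$$\Phi_RM=\mathrm{pr}_{2*}(\rho^*M)\otimes_{k[u]}R.$$
This is exact and preserves colimits in both variables. Write $\Phi_n$ when $R=k[u]/(u^n)$ and $\Phi_\infty$ when $R=k[u^{\pm1}]/k[u]$. For every complex $M$, the object $\Phi_nM$ is an iterated extension of $n$ copies of $M$, and $\Phi_\infty M=\li\Phi_nM$. Thus $\Phi_\infty\C\subseteq\C$. There is a natural exact triangle
\begin{equation}\label{eq:koszul}
M\to\Phi_\infty M\to\Phi_\infty M\to M[1].
\end{equation}

\begin{lem}\label{le:split}
Given finitely many torsion complexes in $\D$, one can choose $\rho$ such that $\Phi_\infty$ sends each of them to the direct sum of its shifted cohomology sheaves.
\end{lem}
\begin{proof}
Let $K$ be the direct sum of all their cohomology sheaves. Let $\Sigma$ contain a closed point in the closure of each associated point of $K$, and take $o$ outside the support of $K$. For general $\lambda\in k$ the support of $\rho_\lambda^*K$ misses $\Sigma$, and so
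$$\Ext^2(K,\rho_\lambda^*K)\cong\Hom(\rho_\lambda^*K,K(-3))^*=0.$$
The functor $R\mapsto\Ext^2(K,\Phi_RK)$ is right exact and is given by tensoring with a finitely generated $k[u]$-module. We have just seen that this module is torsion. As $k[u^{\pm1}]/k[u]$ is divisible, $\Ext^2(K,\Phi_\infty K)=0$. The Milnor sequence for $\li\Phi_nK$ now gives $\Ext^i(\Phi_\infty K,\Phi_\infty K)=0$ for all $i\geq2$. This implies the splitting.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:tors}]
Let $\tau$ be a standard truncation functor. Each torsion complex is a filtered colimit of compact torsion complexes. By Lemma~\ref{le:tight}, it is enough to show that $L\tau(f_2f_1)=0$ for composable morphisms $f_1,f_2\in\J$ between torsion complexes. Choose $\rho$ as in Lemma~\ref{le:split} for the three complexes involved. Then $\Phi_\infty\tau f_i$ is a component of $\Phi_\infty f_i$, which factors through $\C$. Hence $L\Phi_\infty\tau f_i=0$ for $i=1,2$, and \eqref{eq:koszul} gives $L\tau(f_2f_1)=0$.
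\end{proof}

\section{Stability conditions}\label{se:stab}

Write Chern characters as $v=(r,d,e)\in\bbR^3$. Let $v(x)$ denote the product of $v$ with $\mathbf e_x=(1,x,x^2/2)$, which is the formal twist by $\O(x)$. Set
$$q(v)=d^2-2re,\qquad \langle v,v'\rangle=dd'-re'-r'e+\tfrac18rr'.$$
The second form has signature $(2,1)$. The Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
\chi(\mathbf e_x,\mathbf e_y)=\tfrac12\big((y-x+\tfrac32)^2-\tfrac14\big),\qquad
\chi(v,w)=-\langle v,w(\tfrac32)\rangle.
\end{equation}
For $z=\b+i\a$ in the upper half plane $\bbH$ put
$$Z_z(v)=-\tfrac12rz^2+dz-e+\tfrac1{16}r.$$
Let $\coh^\b$ be the category of complexes in $\D$ with cohomology in degrees $-1$ and $0$, such that all Harder--Narasimhan slopes of $H^{-1}$ are $\leq\b$ and all those of $H^0$ are $>\b$. Torsion sheaves have slope $\infty$. We use the following facts; see \cite{Br,AB} and \cite[\S6]{MS}.
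\begin{enumerate}
\item[(S1)] There is a stability condition $(Z_z,\P_z)$ with $\P_z(0,1]=\coh^\b$. Tensoring with $\O(-3)$ takes $\P_z(\p)$ to $\P_{z-3}(\p)$.
\item[(S2)] The slicing $\P_z$ depends continuously on $z$ for Bridgeland's metric. We write $\operatorname{dist}(z,z')$ for the distance between $\P_z$ and $\P_{z'}$.
\item[(S3)] Semistable objects satisfy $q\geq0$.
\item[(S4)] For rational $\b$ the category $\coh^\b$ is noetherian. For irrational $\b$ the category $\P_z(1)$ consists of the sheaves of finite length.
\end{enumerate}
Up to rescaling its imaginary part, $Z_z$ is the usual central charge with parameters $\b$ and $(\a^2+1/8)^{1/2}$. The construction works in any characteristic, since Bogomolov's inequality on the plane follows from $\chi(E,E)\leq1$ for stable $E$.

The form $q$ is negative on $\Ker Z_z$. So (S3) implies that objects in $\P_z(I)$ with bounded central charge have only finitely many Chern characters, provided that the interval $I$ has length $<1$.

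\subsection*{Phases of unbounded complexes}
Let $(\T^z_{>\p},\T^z_{\leq\p})$ be the extension to $\T$ of the t-structure $(\P_z({>}\p),\P_z({\leq}\p))$. For $I=(a,b]$ we write $M_{>a}$, $M_{\leq b}$, and $M_I$ for the truncations of $M$, when $z$ is understood. For a class $\U$ put $\U_I=\{U_I\mid U\in\U\}$, and define the closed set
$$\Ph_z\U=\{\p\in\bbR\mid \U_{(\p-\e,\p+\e]}\neq0\text{ for all }\e>0\}.$$
If it misses $[a,b]$, then $\U_{(a,b]}=0$. It is non-empty when $\U\neq0$, because for compact $X$ the group $\Hom(X,M)$ depends only on a bounded truncation of $M$.

\begin{lem}\label{le:image}
Let $I$ be an interval whose closure lies in $(\psi,\psi+1)$. Let $M\to N$ be a morphism between filtered colimits of objects from $\P_z(I)$. If $M$ or $N$ is compact, then the image in $\Ind\P_z(\psi,\psi+1]$ belongs to $\P_z(I)$.
\end{lem}
\begin{proof}
This is clear when both are compact. In general the image is a filtered colimit of objects in $\P_z(I)$ which are subobjects of the compact object $N$, or quotients of the compact object $M$. The function $\Im(e^{-i\pi\psi}Z_z)$ is bounded on them, and hence so is $Z_z$. They have only finitely many Chern characters, so the system stabilizes.
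\end{proof}

\subsection*{Graded classes}
The rest of this section is elementary geometry. With $N_z(v)=\frac12r|z|^2-d\b+e-\frac1{16}r$ one has
\begin{equation}\label{eq:form}
\a^2\langle v,w\rangle=\Re\big(Z_z(v)\overline{Z_z(w)}\big)-N_z(v)N_z(w).
\end{equation}
Thus the rays on which $\langle v,v\rangle\geq0$ form a cylinder, with coordinates $\arg Z_i(v)$ and $N_i(v)/|Z_i(v)|$. A \emph{graded class} is a point $v=(\tau,s)$ of its universal cover $\bbR\times[-1,1]$. We use the same letter for a vector on the ray. It determines a continuous function $\p_v\colon\bbH\to\bbR$ by
$$Z_z(v)\in\bbR_{>0}\,e^{i\pi\p_v(z)},\qquad\p_v(i)=\tau/\pi.$$
The shift $v[1]=(\tau+\pi,-s)$ adds $1$ to this function. The polynomial $z\mapsto Z_z(v)$ has real roots $x_j$, at most two in number, and therefore
\begin{equation}\label{eq:phase}
\p_v(z)=n+\frac1\pi\sum_j\arg(z-x_j)\quad\text{with }n\in\bbZ.
\end{equation}
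Hence $\p_v$ is strictly decreasing in $\Re z$, unless $v$ is a \emph{point class}, that is, $r=d=0$. In that case $\p_v$ is a constant integer.

For $(z,\p)\in\bbH\times\bbR$ the functional $\Im(e^{-i\pi\p}Z_z)$ is the pairing with a vector of positive square. So it is a positive multiple of
$$\Im(e^{-it}Z_i)+\xi N_i\quad\text{with}\quad|\xi|<1.$$
This defines a continuous map
$$\Pi\colon\bbH\times\bbR\to\bbR\times(-1,1),\qquad(z,\p)\mapsto(t,\xi),$$
normalized by $\Pi(i,\p)=(\pi\p,0)$. The assignment $z\mapsto\Ker Z_z$ identifies $\bbH$ with the space of negative lines in $\bbR^3$. Therefore $\Pi$ is a fibre bundle with connected fibres. The fibre over a functional is the geodesic formed by the negative lines in its kernel.

For $v=(\tau,s)$ put $\ell_v(\xi)=\tau+\arcsin(s\xi)$. Then
\begin{equation}\label{eq:sign}
\sgn(\p_v(z)-\p)=\sgn(\ell_v(\xi)-t)\quad\text{when }\Pi(z,\p)=(t,\xi).
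\end{equation}
Indeed, the functional vanishes on $v$ precisely along the graphs of the functions $\p_{v[n]}$, and also precisely along the graphs of the functions $\ell_{v[n]}$. One matches these graphs, and the regions between them, at $z=i$.

Two properties of the functions $\ell_v$ are used repeatedly. They are $1$-Lipschitz in the variable $\arcsin\xi$. Moreover, $\ell_w-\ell_v$ is strictly increasing, constant, or strictly decreasing according to the sign of $s_w-s_v$.

\subsection*{Concave and convex functions}
Call $c\colon\bbH\to\bbR$ \emph{concave} if it is locally the minimum of a compact family of functions $\p_v$. A graded class $v$ \emph{touches} $c$ at $z$ if $\p_v\geq c$ near $z$, with equality at $z$. \emph{Convex} functions, and the classes touching them, are defined by reversing the order. The following lemma has an evident analogue for them.

\begin{lem}\label{le:concave}
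Let $c$ be concave.
\begin{enumerate}
\item There is a function $\hat c$ on $(-1,1)$ such that $\sgn(c(z)-\p)=\sgn(\hat c(\xi)-t)$ when $\Pi(z,\p)=(t,\xi)$.
\item Let $\Pi(z,c(z))=(t,\xi)$. Then $v$ touches $c$ at $z$ if and only if $\ell_v\geq\hat c$ everywhere, with equality at $\xi$. In that case $\p_v\geq c$ on all of $\bbH$.
\item The touching classes form a bounded set. The function $\hat c$ extends to $[-1,1]$ and is $1$-Lipschitz in $\arcsin\xi$.
\item For each $z$ there are sequences $z_n^\pm\to z$ with the following property. If $v_n^\pm$ touches $c$ at $z_n^\pm$ and accumulates at $v^\pm$, then every class touching $c$ at $z$ is a non-negative linear combination of $v^+$ and $v^-$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:sign}, the sign of $c(z)-\p$ is locally constant on the fibres of $\Pi$. So it descends to the strip, where it is locally the sign of $\min_v\ell_v(\xi)-t$. For fixed $\xi$ both signs occur, and each zero is a change from $+$ to $-$ as $t$ increases. There is thus a unique zero $\hat c(\xi)$, and locally $\hat c=\min_v\ell_v$.

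(2) Touching means that $\ell_v\geq\hat c$ near $\xi$, with equality at $\xi$. Suppose that $\hat c(\xi_1)>\ell_v(\xi_1)$, say with $\xi_1>\xi$. The largest point $\xi_2$ at which $\hat c-\ell_v$ attains its minimum on $[\xi,\xi_1]$ is an interior point. Choose $w$ with $\ell_w\geq\hat c$ near $\xi_2$ and equality at $\xi_2$. Then $\ell_w-\ell_v$ has a local minimum, so it is constant. Hence $\hat c-\ell_v$ is minimal on a neighbourhood of $\xi_2$, a contradiction.

(3) This follows from (2), since $\hat c$ is the infimum of the functions $\ell_v$ with $v$ touching, and $|\ell_v-\tau_v|\leq\pi/2$.

(4) Choose $z_n^\pm$ corresponding to points $\xi_n^-<\xi<\xi_n^+$. If $v$ touches at $z$, then (2) gives $s_{v^+}\leq s_v\leq s_{v^-}$. All three classes have phase $c(z)$ at $z$. The classes with this property are the rays of a two-dimensional convex cone, and $s$ parametrizes them monotonically.
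\end{proof}

\begin{lem}\label{le:sandwich}
Let $c$ be concave, $y$ convex, and $c\leq y$. Then there are a limit $v$ of classes touching $c$ and a limit $w$ of classes touching $y$ such that
$$\tau_w-\tau_v\geq|\arcsin s_w-\arcsin s_v|.$$
\end{lem}
\begin{proof}
It suffices to achieve $\ell_v\leq\ell_w$ and to evaluate at $\pm1$. Let $\hat y-\hat c$ attain its minimum $\delta\geq0$ at $\xi_0\in[-1,1]$. If $v,w$ touch at a point $\xi$, then $\ell_w-\ell_v$ is $\geq\delta$ at $\xi$ and $\leq\delta$ at $\xi_0$. Letting $\xi$ tend to $\xi_0$ from the right, we obtain a pair touching at $\xi_0$ with $s_w\geq s_v$. From the left we obtain one with $s_w\leq s_v$.

If $\xi_0=\pm1$, the one available pair does the job. Otherwise, the values of $s$ for the classes touching $\hat c$ at $\xi_0$ form an interval, as do those for $\hat y$, and the two intervals meet. Taking $s_v=s_w$ gives $\ell_w=\ell_v+\delta$.
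\end{proof}

\section{Extremal phases}\label{se:ext}

For classes $\U$ and $\V$ of objects we write $\U\pitchfork\V$ if every composite $X\to U\to V[1]$ with $X\in\D$, $U\in\U$, and $V\in\V$ is zero. For example, $\C\pitchfork\Y$. The aim of this section is the following result.

\begin{thm}\label{th:sep}
Let $\U$ be tight and $\U\pitchfork\V$. If $z\in\bbH$ and $|\delta-\frac32|\leq\frac15$, then
$$\Ph_z\U\cap\Ph_{z-\delta}\V\subseteq\bbZ.$$
\end{thm}

The objects involved have no Chern characters, so we begin by attaching numerical data to them. Call a class $\U$ \emph{bounded} if it is non-zero and lies in some $\T^z_{>a}\cap\T^z_{\leq b}$. Then
$$\p^-_\U(z)=\min\Ph_z\U\quad\text{and}\quad\p^+_\U(z)=\max\Ph_z\U$$
are defined for all $z$, and they are $1$-Lipschitz with respect to $\operatorname{dist}$.

\begin{lem}\label{le:approx}
Let $\U$ be bounded and tight, and let $\V$ be bounded. Fix $z\in\bbH$ and $0<\e<\frac18$, and put $c=\p^-_\U(z)$ and $y=\p^+_\V(z)$.
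\begin{enumerate}
\item There are $0\neq J\in\P_z(c-\e,c+\e]$ and a morphism $X\to J$ in $\D$ which factors through an object of $\U$ and has its fibre in $\P_z({>}c-\e)$.
\item There are $0\neq S\in\P_z(y-\e,y+\e]$ and a morphism $S\to V$ with $V\in\V$ whose cone lies in $\T^z_{\leq y+\e}$.
\item If $\operatorname{dist}(z,z')<\frac14$, then $J\in\P_{z'}({\geq}\p^-_\U(z'))$ and $S\in\P_{z'}({\leq}\p^+_\V(z'))$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $I=(c-\e/2,c+\e]$. Since $\U_I\neq0$, tightness provides $U\to X'$ with $U\in\U$ and $X'\in\D$ such that $U_I\to X'_I$ is non-zero. Let $J$ be its image in $\Ind\P_z(c-\e,c-\e+1]$. By Lemma~\ref{le:image} it lies in $\P_z(I)$. Write $U=\li X_i$ with $X_i\in\P_z({>}c-\e/2)$, and take $X=X_i$ such that $(X_i)_I\to J$ is an epimorphism.

(2) Let $I=(y-\e,y+\e/2]$. Choose a non-zero morphism from an object of $\P_z(I)$ to some $V_I$, and let $S$ be its image in $\Ind\P_z(y+\e-1,y+\e]$. Use Lemma~\ref{le:image} and compose with $V_I\to V$.

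(3) Let $J\to B$ be a morphism with $B\in\P_{z'}({<}\p^-_\U(z'))$. Its composite with $X\to J$ factors through $\U$ and is therefore zero. So it factors through the cone of $X\to J$. The phases of this cone at $z'$ exceed $c+\frac34-\e>\p^-_\U(z')$, and the morphism is zero. The argument for $S$ is dual.
\end{proof}

Let $\e$ tend to zero. By (S3), the Chern characters of the objects $J$, suitably rescaled, accumulate at a graded class $v$ with $\p_v(z)=c$. We have $q(v)\geq0$, because this inequality defines a convex cone among the vectors of a fixed phase. We call such a class \emph{extremal} for $\U$ at $z$. The objects $S$ give extremal classes for $\V$ in the same way.

\begin{lem}\label{le:extremal}
The function $\p^-_\U$ is concave and $\p^+_\V$ is convex. Extremal classes touch them, and all touching classes satisfy $q\geq0$.
\end{lem}
\begin{proof}
If $v$ is extremal for $\U$ at $z$, then $\p_v\geq\p^-_\U$ on a neighbourhood of $z$ of locally uniform size, by Lemma~\ref{le:approx}(3). So on a small disc, $\p^-_\U$ is the minimum of the functions $\p_v$, where $v$ runs through the closure of the set of classes extremal at points of that disc. The same applies to $\V$. The last assertion follows from Lemma~\ref{le:concave}(4).
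\end{proof}

\begin{lem}\label{le:mono}
For $\delta\geq0$ we have $\P_z({>}\p)\subseteq\P_{z-\delta}({>}\p)$, and likewise with $\geq$ in place of $>$. If $\delta>0$ and $\p\notin\bbZ$, then $\P_z({>}\p-\eta)\subseteq\P_{z-\delta}({>}\p+\eta)$ for some $\eta>0$.
\end{lem}
\begin{proof}
A single non-zero compact object $E$ forms a bounded tight class. Let $v$ touch $\p^-_E$ at $z-\delta$. By \eqref{eq:phase} and Lemma~\ref{le:concave}(2),
$$\p^-_E(z-\delta)=\p_v(z-\delta)\geq\p_v(z)\geq\p^-_E(z).$$
For $\delta>0$, the difference $\p_v(z-\delta)-\p_v(z)$ has a positive lower bound when $\p_v(z)$ ranges over a compact subset of $\bbR\setminus\bbZ$. This gives the second assertion.
\end{proof}

Combining this with Serre duality and (S1), we obtain for $0\leq\delta\leq3$
\begin{equation}\label{eq:window}
\Hom\big(\P_z({>}\p),\T^{z-\delta}_{\leq\p}\big)=0,\qquad
\Hom\big(\P_z({\leq}\p),\T^{z-\delta}_{>\p}[2]\big)=0.
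\end{equation}

\begin{lem}\label{le:slice}
Let $\U$ be tight, $\U\pitchfork\V$, and $0\leq\delta\leq3$. For $I=(a,b]$ form $\U_I$ at $z$ and $\V_I$ at $z-\delta$. Then $\U_I$ is tight and $\U_I\pitchfork\V_I$.
\end{lem}
\begin{proof}
A morphism from a compact object to $U_I$ factors through $X_I\to U_I$ for some $X\to U$ with $X$ compact. Factor the latter as $X\to U'\to X'\to U$. Truncating shows that $\U_I$ is tight. The composite $f\colon X\to X'$ satisfies $\Hom(f,V[1])=0$ for all $V\in\V$. By \eqref{eq:window} we may apply Lemma~\ref{le:mukai} first at $a$ and then at $b$. This gives $\Hom(f_I,V_I[1])=0$.
\end{proof}

Now we turn the vanishing of extensions into an inequality.

\begin{prop}\label{pr:euler}
Let $\U\pitchfork\V$, with both classes bounded and $\U$ tight. Let $0\leq\delta\leq3$, and put $c=\p^-_\U(z)$ and $y=\p^+_\V(z-\delta)$. Suppose that $c<y+1$ and that
$$\P_z({>}c-\eta)\subseteq\P_{z-\delta}({>}y+\eta)\quad\text{for some }\eta>0.$$
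Then $\chi(v,w)\geq0$ whenever $v$ touches $\p^-_\U$ at $z$ and $w$ touches $\p^+_\V$ at $z-\delta$.
\end{prop}
\begin{proof}
Take $X\to J$ and $S\to V$ as in Lemma~\ref{le:approx}, with $\e$ small, at points close to $z$ and to $z-\delta$ respectively. By Lemma~\ref{le:concave}(4) and bilinearity it is enough to show $\chi(J,S)\geq0$.

Let $K$ be the fibre of $X\to J$ and $Q$ the cone of $S\to V$. By (S2), the objects $K,X,J$ lie in $\P_{z-\delta}({>}y+\eta)$, while $S,Q$ lie in $\T^{z-\delta}_{\leq y+\eta}$. Thus $\Hom(J,S[j])=0$ for $j\leq0$. Let $h\colon J\to S[1]$. The composite $X\to J\to S[1]\to V[1]$ vanishes since $\U\pitchfork\V$. As $\Hom(X,Q)=0$, the morphism $h$ vanishes on $X$. As $\Hom(K,S)=0$, it is zero.

For $j\geq3$ we have $\Hom(J,S[j])^*\cong\Hom(S[j-2],J(-3))$. At $z-3$, the phases of $J(-3)$ are close to $c$. Those of $S[1]$ are bounded below by a number close to $y+1$, by Lemma~\ref{le:mono}. So this group vanishes too, and $\chi(J,S)=\dim\Hom(J,S[2])$.
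\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sep}]
Suppose that a non-integer $\p$ lies in both sets. After shifting both classes we may assume $0<\p<1$. Let $I$ be a small interval around $\p$. By Lemmas~\ref{le:mono} and \ref{le:slice}, Proposition~\ref{pr:euler} applies to $\U_I$ and $\V_I$. Shrinking $I$ and passing to a limit, we find graded classes $v,w$ with
$$\p_v(z)=\p=\p_w(z-\delta),\qquad q(v),q(w)\geq0,\qquad\chi(v,w)\geq0.$$

Write $z=\b+i\a$. The equation $\Im(e^{-i\pi\p}Z_z(\mathbf e_x))=0$ reads
$$(x-\b)^2+2\a\cot(\pi\p)(x-\b)-(\a^2+\tfrac18)=0.$$
Its roots $x_-<\b<x_+$ satisfy $x_+-x_->1/\sqrt2$. The classes of phase $\p$ at $z$ with $q\geq0$ are the non-negative combinations of $\mathbf e_{x_+}$ and $-\mathbf e_{x_-}$. At $z-\delta$ the same holds with $x_\pm-\delta$. Since $\frac15<\frac12<\frac1{\sqrt2}-\frac15$, formula \eqref{eq:RR} gives
$$\chi(\mathbf e_{x_\pm},\mathbf e_{x_\pm-\delta})<0\quad\text{and}\quad\chi(\mathbf e_{x_\pm},\mathbf e_{x_\mp-\delta})>0.$$
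Hence $\chi(v,w)<0$, a contradiction.
\end{proof}

\section{The phase of a point}\label{se:point}

Theorem~\ref{th:sep} says nothing about integer phases, where the skyscraper sheaves live. We remove this exception for one stability condition.

\begin{thm}\label{th:point}
Suppose that $\C$ is not torsion. Then there are $z_0\in\bbH$ and $\eta>0$ such that
$$-\eta\in\Ph_{z_0}\C\quad\text{and}\quad[-\eta,\eta]\cap\Ph_{z_0-3/2}\Y=\varnothing.$$
\end{thm}

In this section a real index $\b$ stands for $\b+i\in\bbH$. Given irrational numbers $\b_1<\b_2$, consider the functors
$$M^+=\tau^{\b_2}_{\leq0}\,\tau^{\b_1}_{>0}M\quad\text{and}\quad M^\circ=\tau^{\b_2}_{\leq0}\,\tau^{\b_1}_{\geq0}M,$$
where $\tau^\b$ denotes truncation by phases at $\b$. The t-structures involved are nested, by Lemma~\ref{le:mono}. For compact $X$, the object $X^+$ is the torsion-free Harder--Narasimhan subquotient of $H^0X$ with slopes in $(\b_1,\b_2]$. By (S4) there is an exact triangle
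\begin{equation}\label{eq:circ}
X^+\to X^\circ\to F[-1]\to X^+[1]
\end{equation}
with $F$ a sheaf of finite length.

Assume that $\C$ is not torsion. Then $\C^+\neq0$ when the interval $[\b_1,\b_2]$ is large, by tightness. After subdividing we may assume in addition that $\b_2-\b_1\leq\frac15$. Put $\g_j=\b_j-\frac32$.

\begin{lem}\label{le:cross}
There is $0<\eta<1$ such that each $\p$ with $0<|\p|\leq\eta$ lies in $\Ph_\b\C$ for some $\b\in[\b_1,\b_2]$.
\end{lem}
\begin{proof}
By tightness there is $f\in\J$ with $f^+\neq0$. Let $G_\p=\tau^{\b_2}_{\leq\p}\tau^{\b_1}_{>\p}$. For small $\p>0$ we have $G_\p f=f^+$. For small $\p<0$ the two morphisms agree at the generic point, by (S4). Hence $G_\p\C\neq0$ in both cases. If $\p$ were outside $\Ph_\b\C$ for all $\b\in[\b_1,\b_2]$, then $\tau^\b_{>\p}C$ would be locally constant in $\b$ for each $C\in\C$, by (S2). This would give $G_\p\C=0$.
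\end{proof}

By Theorem~\ref{th:sep}, no $\p$ with $0<|\p|\leq\eta$ lies in $\Ph_\g\Y$ for any $\g\in[\g_1,\g_2]$. So for $Y\in\Y$ the truncation
$$W=Y_{(-\e,\e]},$$
taken at $\g$, depends neither on $\e\in(0,\eta]$ nor on $\g\in[\g_1,\g_2]$. We have to show that it vanishes.

\begin{lem}\label{le:W}
We have $\Hom(f^\circ,\Phi_nW[1])=0$ for all $f\in\J$, all $n$, and all actions $\rho$ as in \S\ref{se:tors}.
\end{lem}
\begin{proof}
Each $f\in\J$ is a composite of $n$ morphisms in $\J$, so we may assume $n=1$. Let $X$ be the source or the target of $f$. Since $\b_j-3<\g_2<\b_j$, Lemma~\ref{le:mono} shows that the phases at $\g_2$ of
$$\tau^{\b_1}_{\geq0}X,\qquad(\tau^{\b_1}_{<0}X)(-3),\qquad\tau^{\b_2}_{>0}X,\qquad X^\circ(-3)$$
are $\geq0$, $<0$, $>0$, and $\leq0$ respectively. Choose $\e$ so small that those of the second object are $\leq-\e$ and those of the third are $>\e$. By Serre duality, Lemma~\ref{le:mukai} applies first to $\tau^{\b_1}_{\geq0}f$ and $Y_{>-\e}$, and then to $f^\circ$ and $Y_{(-\e,\e]}$.
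\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:point}]
It suffices to prove $W=0$ for each $Y\in\Y$. Then we take $z_0=\b+i$, where $\b$ is given by Lemma~\ref{le:cross} for $\p=-\eta$.

Choose a rational number $b$ with $\g_2<b<\b_1$. By tightness there is a morphism $C\to X$ with $C\in\C$ and $X\in\D$ such that $C^+\to X^+$ is non-zero. Its image $J$ in $\Ind\coh^b$ is compact, by (S4). Being a subobject of $X^+$ in $\coh^b$, it is a torsion-free sheaf with slopes in $(b,\b_2]$. By Lemma~\ref{le:tight} there are morphisms $X_0\to X_1\to C$, the first one in $\J$, such that $X_0^+\to J$ is an epimorphism in $\coh^b$. Let $F$ be the sheaf in \eqref{eq:circ} for $X_1$.

Suppose $W\neq0$. Then $\p^+_W$ vanishes on $[\g_1,\g_2]$. Let $S\to W$ be given by Lemma~\ref{le:approx}(2) at $\g_2$, with $\e$ so small that $J\in\P_{\g_2}({>}\e)$. Put $E=S[1]$. By Lemmas~\ref{le:approx}(3) and \ref{le:mono}, we have $E\in\coh^{\g_2}\cap\coh^{\g}$ for some $\g<\g_2$ independent of $\e$. We claim that
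\begin{equation}\label{eq:count}
\chi(J,E)\leq\len(F)\cdot\rk H^0E.
\end{equation}

Choose $\rho$ such that $\Sigma$ is the support of $F$ and $H^0E$ is locally free at $o$. The maps
$$\Hom(J,\Phi_nE)\to\Hom(J,\Phi_nW[1])\to\Hom(X_0^+,\Phi_nW[1])$$
are injective. For the first one, use that the cone of $\Phi_nS\to\Phi_nW$ lies in $\T^{\g_2}_{\leq\e}$. For the second, use that the kernel of $X_0^+\to J$ lies in $\P_{\g_2}({>}0)$. By Lemma~\ref{le:W}, it follows that no non-zero morphism $J\to\Phi_nE$ induces a morphism $X_1^+\to\Phi_nE$ which extends to $X_1^\circ$. Thus \eqref{eq:circ} gives an injection
$$\Hom(J,\Phi_nE)\to\Hom(F,\Phi_nE[2])\cong\Hom(\Phi_nH^0E,F)^*.$$
The fibre of $\Phi_nH^0E$ at $x\in\Sigma$ is the restriction of $H^0E$ to a subscheme of length $n$ of the line through $x$ and $o$. Its dimension is $n\rk H^0E+O(1)$. On the other hand, $\Hom(J,\Phi_nE[j])=0$ for $j\neq0,1$, since $J\in\coh^{\g_2}$ and $J(-3)\in\P_{\g_2}({\leq}0)$. Therefore
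$$n\,\chi(J,E)\leq\len(F)\cdot\big(n\rk H^0E+O(1)\big),$$
and the claim follows.

Now let $\e\to0$. A class $w$ touching $\p^+_W$ at $\g_2$ satisfies $\p_w(\g_1)\leq0=\p_w(\g_2)$, so it is a point class by \eqref{eq:phase}. Hence the Chern character $(r,d,e)$ of $E$ satisfies $e>0$ and $r,d=o(e)$. The slopes of $H^{-1}E$ are $\leq\g$, and those of $H^0E$ are $>\g_2$. So
$$(\g_2-\g)\rk H^{-1}E\leq d-\g_2r=o(e),$$
and $\rk H^0E=r+\rk H^{-1}E=o(e)$. But $\chi(J,E)=e\rk J+o(e)$ with $\rk J>0$. This contradicts \eqref{eq:count}.
\end{proof}

\section{Arcs of phases}\label{se:arcs}

Assume that $\C$ is not torsion and that $\C\neq\T$. Fix $z_0$ and $\eta$ as in Theorem~\ref{th:point}. The sets $\Ph_{z_0}\C$ and $\Ph_{z_0-3/2}\Y$ are non-empty, closed, and invariant under $\bbZ$. They are disjoint by Theorems~\ref{th:sep} and \ref{th:point}. So we can choose numbers
$$\cdots<a_g<b_g<a_{g+1}<\cdots\qquad(g\in\bbZ)$$
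outside both sets, such that $(a_g,b_g)$ meets the first set and not the second, while $(b_g,a_{g+1})$ meets the second and not the first. We arrange that $a_{g+m}=a_g+1$ and $b_{g+m}=b_g+1$ for some $m\geq1$, and that $-\eta\in(a_0,b_0)$.

\begin{thm}\label{th:arcs}
We have $m=1$.
\end{thm}

The proof needs two lemmas. In both, $\U$ and $\V$ are bounded classes with $\U$ tight and $\U\pitchfork\V$, and we put
$$c(z)=\p^-_\U(z),\qquad y(z)=\p^+_\V(z-\tfrac32).$$
Note that $Z_{z-3/2}(w)=Z_z(w(\frac32))$. So $y$ is convex. By \eqref{eq:RR} and Lemma~\ref{le:mono}, Proposition~\ref{pr:euler} takes the following form:
\begin{equation}\label{eq:repel}
0<c(z)-y(z)<1\ \Longrightarrow\ \langle v,w\rangle\leq0
\end{equation}
for all $v$ touching $c$ at $z$ and all $w$ touching $y$ at $z$.

\begin{lem}\label{le:persist}
Either $y<c$ on all of $\bbH$, or $c\leq y$ on all of $\bbH$.
\end{lem}
\begin{proof}
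Otherwise there is a sequence $z_n\to z$ with $y(z_n)<c(z_n)$ and $y(z)=c(z)$. Choose touching classes at $z_n$ and pass to limits $v,w$. They have the same phase at $z$, and $\langle v,w\rangle\leq0$ by \eqref{eq:repel}. Since $|N_z|\leq|Z_z|$ on graded classes, formula \eqref{eq:form} forces $v=w$. Then $c\leq\p_v\leq y$ everywhere by Lemma~\ref{le:concave}(2), a contradiction.
\end{proof}

The second lemma says that a gap between $y$ and $c$ is wide somewhere.

\begin{lem}\label{le:wide}
Suppose $y<c$. If $(\tau,s)$ is a limit of classes touching $c$, then $\hat y(-s)\leq\tau-\pi/2$. If it is a limit of classes touching $y$, then $\hat c(s)\geq\tau+\pi/2$.
\end{lem}
\begin{proof}
We prove the first assertion; the second is symmetric. By continuity we may assume that $v=(\tau,s)$ touches $c$ at some $z$. If $|s|=1$, then $\hat y(-s)\leq\ell_v(-s)=\tau-\pi/2$.

Let $|s|<1$, so that $\langle v,v\rangle>0$. The kernel of the functional $\Im(e^{-i\pi c(z)}Z_z)$ has signature $(1,1)$ and contains $v$. So it contains a negative line orthogonal to $v$. Moving along the fibre of $\Pi$, which is allowed by Lemma~\ref{le:concave}(2), we may assume that this line is $\Ker Z_z$. This means $N_z(v)=0$. Now \eqref{eq:form} and \eqref{eq:repel} give $y(z)\leq\p_v(z)-\frac12$.

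It remains to check that $\Pi(z,\p_v(z)-\frac12)=(\tau-\pi/2,-s)$. By \eqref{eq:form}, applied at $z$ and at $i$, both points represent the functional $\langle-,v\rangle$. Both lie between the graphs of $\ell_{v[-1]}$ and $\ell_v$, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:arcs}]
Form $\U_g=\C_{(a_g,b_g]}$ at $z_0$ and $\V_g=\Y_{(b_g,a_{g+1}]}$ at $z_0-\frac32$. These classes stay fixed from now on. Lemma~\ref{le:slice}, applied to the intervals $(a_g,a_{g+1}]$ and $(b_g,b_{g+1}]$, gives
$$\U_g\pitchfork\V_g\quad\text{and}\quad\U_{g+1}\pitchfork\V_g.$$
Put $c_g(z)=\p^-_{\U_g}(z)$ and $y_g(z)=\p^+_{\V_g}(z-\frac32)$. Evaluating at $z_0$ and using Lemma~\ref{le:persist}, we find
$$c_g\leq y_g<c_{g+1}\quad\text{on }\bbH.$$
Moreover $c_m=c_0+1$, and Theorem~\ref{th:point} gives
\begin{equation}\label{eq:straddle}
c_0(z_0)<0<y_0(z_0).
\end{equation}

We first show that $c_0<y_0$ everywhere. Suppose $c_0(z)=y_0(z)$. This number is an integer $n$, by Theorem~\ref{th:sep}. Let $v$ and $w$ touch $c_0$ and $y_0$ at $z_0$. Then
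$$\p_v(z_0)<0<\p_w(z_0)\quad\text{and}\quad\p_w(z)\leq n\leq\p_v(z).$$
By \eqref{eq:phase}, the range of a non-constant phase function is an open interval with integer end points and length at most $2$. So $n=0$, and both functions have range $(-1,1)$. For a class with this range we have $r>0$, and the phase has the sign of $d-r\Re z$. The inequalities for $v$ give $\Re z<\Re z_0$, and those for $w$ give $\Re z>\Re z_0$. This is absurd.

Now suppose $m\geq2$, so that $c_2\leq c_0+1$. Apply Lemma~\ref{le:sandwich} to $c_1\leq y_1$, and let $v=(\tau,s)$ and $w$ be the resulting classes. Lemma~\ref{le:wide}, for $y_0<c_1$ and for $y_1<c_2$, gives
$$\hat y_0(-s)\leq\tau-\pi/2\quad\text{and}\quad\hat c_2(s_w)\geq\tau_w+\pi/2.$$
The Lipschitz property of $\hat c_2$ turns the second inequality into $\hat c_2(s)\geq\tau+\pi/2$.

Suppose $|s|<1$. From $c_2\leq c_0+1$ we get $\hat c_2(s)\leq\hat c_0(-s)+\pi$. Hence $\hat y_0(-s)\leq\hat c_0(-s)$, contrary to $c_0<y_0$.

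Suppose $|s|=1$. Then the Lipschitz property gives $\hat y_0\leq\ell_v\leq\hat c_2$ on all of $[-1,1]$. We have $q(v)+\frac18r^2=\langle v,v\rangle=0$, and $q(v)\geq0$ by Lemma~\ref{le:extremal}. So $v$ is a point class and $\p_v$ is an integer $n$. Thus $y_0\leq n\leq c_0+1$, and \eqref{eq:straddle} gives $0<n<1$. This contradiction completes the proof.
\end{proof}

\begin{cor}\label{co:trunc}
Put $a=a_0$ and $b=b_0$. Then $\C$ is closed under truncation for the t-structure with heart $\P_{z_0}(a,a+1]$, and $C_{(a,a+1]}=C_{(a,b]}$ for all $C\in\C$.
\end{cor}
\begin{proof}
Objects of $\Y$ are truncated at $z_0-\frac32$, and all others at $z_0$. Since $m=1$, we have $C_{\leq a}=C_{\leq b-1}$ for $C\in\C$, and $Y_{>a}=Y_{>b}$ for $Y\in\Y$. This gives the second assertion. For the first, by Lemma~\ref{le:tight} it is enough to show that $(ff')_{>a}\in\J$ for composable $f,f'\in\J$.

Write $f\colon X\to X'$, and let $h\colon X'_{>a}\to Y$ be a morphism with $Y\in\Y$. By \eqref{eq:window} it factors through $Y_{>b}$. The morphism $f_{\leq a}$ factors through some $C_{\leq b-1}$, and hence through a compact object $B\in\P_{z_0}({\leq}b-1)$. So the composite of $hf_{>a}$ with $X_{\leq a}[-1]\to X_{>a}$ factors through a morphism $B[-1]\to Y_{>b}$. The latter is zero by \eqref{eq:window}. Therefore $hf_{>a}$ extends to a morphism $X\to Y$. This is annihilated by $f'$, and so $hf_{>a}f'_{>a}=0$.
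\end{proof}

\section{The telescope conjecture}\label{se:tel}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~A]
Let $\C$ be a proper smashing subcategory, and assume first that $k$ is algebraically closed. If $\C$ is torsion, then Proposition~\ref{pr:crit} applies to the standard t-structure, by Proposition~\ref{pr:tors} and because $\coh\bbP^2$ is noetherian.

Otherwise, take the t-structure from Corollary~\ref{co:trunc} and let $I=(a,b]$. Consider a morphism between objects of $\C$ in the heart which factors through a compact object $X$. It also factors through $X_I$. Two applications of Lemma~\ref{le:image} show that its image is compact. Here we may first increase the left end point of $I$ slightly, since $a\notin\Ph_{z_0}\C$. So Proposition~\ref{pr:crit} applies again.

Now let $k$ be arbitrary, and let $p\colon\bbP^2_{\bar k}\to\bbP^2_k$ be the projection. The localizing subcategory $\bar\C$ generated by $p^*\C$ is generated by a set. Its right orthogonal is $\{M\mid p_*M\in\C^\perp\}$, which is closed under coproducts. So $\bar\C$ is smashing, and hence generated by compact objects. Also $p_*\bar\C\subseteq\C$.

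For $f\in\J$, the morphism $p^*f$ therefore factors through a compact object $E\in\bar\C$. This factorization descends to a finite extension $k'$ of $k$, say through $E'$. The direct image of $E'$ on $\bbP^2_k$ is compact. It is a direct summand of $p_*E$, so it lies in $\C$. Since $f$ is a direct summand of $f\otimes_kk'$, it factors through this object. Lemma~\ref{le:tight} holds over any field, so all morphisms from compact objects to $\C$ factor through compact objects of $\C$. Thus these objects generate $\C$.

The statement about $A$ follows from Beilinson's equivalence \cite{Be}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The localizing subcategory $\C$ generated by $\X$ is smashing, and $\C\cap\D=\X$ by \cite{N2}. So the assertions about t-structures follow from Proposition~\ref{pr:tors} and Corollary~\ref{co:trunc}. In the second case, the additive function $\Re(e^{-i\pi(a+b)/2}Z_{z_0})$ has a positive lower bound on the non-zero objects of $\P_{z_0}(a,b]$. Hence the restricted heart is a length category. Its simple objects are the required bricks.
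\end{proof}

One consequence extends Pirozhkov's theorem that the plane has no phantoms \cite{P} from admissible to arbitrary thick subcategories.

\begin{cor}
Let $k$ be algebraically closed. Every non-zero thick subcategory of $\bfD^b(\coh\bbP^2_k)$ contains an object with non-zero Chern character. If it is proper and not torsion, then its Grothendieck group is free on the bricks in Theorem~B.
\end{cor}
\begin{proof}
Non-zero sheaves and non-zero objects of $\P(a,b]$ have non-zero Chern character. The Grothendieck group of a category with a bounded t-structure is that of its heart.
\end{proof}

The standard t-structure does not suffice in Theorem~B.

\begin{exm}
Let $E$ be the derived dual of the ideal sheaf of a closed point. It is a brick without negative self-extensions, so it is the only simple object in the heart of a bounded t-structure on the thick subcategory it generates. All Chern characters in this subcategory are multiples of $(1,0,-1)$. Hence it does not contain $H^0E=\O$.
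\end{exm}

\begin{rem}
The proof uses three properties of the plane: the Grothendieck group has rank $3$, the coefficient $\frac18$ in the form $\langle-,-\rangle$ is positive, and there are enough translations. For a del Pezzo surface with canonical class $K$ the corresponding coefficient is $K^2/8-1$, which is positive only for the plane. We make no claim about other surfaces.
\end{rem}

\begin{thebibliography}{99}

\bibitem{An} B. Antieau, A local-global principle for the telescope conjecture, Adv. Math. 254 (2014).

\bibitem{AGH} B. Antieau, D. Gepner, and J. Heller, $K$-theoretic obstructions to bounded t-structures, Invent. Math. 216 (2019).

\bibitem{AB} D. Arcara and A. Bertram, Bridgeland-stable moduli spaces for $K$-trivial surfaces, J. Eur. Math. Soc. 15 (2013).

\bibitem{BF} P. Balmer and G. Favi, Generalized tensor idempotents and the telescope conjecture, Proc. Lond. Math. Soc. 102 (2011).

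\bibitem{Be} A. A. Beilinson, Coherent sheaves on $\bbP^n$ and problems of linear algebra, Funct. Anal. Appl. 12 (1978).

\bibitem{Br} T. Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).

\bibitem{BHLS} R. Burklund, J. Hahn, I. Levy, and T. M. Schlank, $K$-theoretic counterexamples to Ravenel's telescope conjecture, arXiv:2310.17459.

\bibitem{EL} A. Elagin and V. A. Lunts, Thick subcategories on curves, arXiv:2007.02134.

\bibitem{F} A. S. Frolov, A smooth non-compactly generated category, arXiv:2610.14874.

\bibitem{Ke} B. Keller, A remark on the generalized smashing conjecture, Manuscripta Math. 84 (1994).

\bibitem{Kr} H. Krause, Smashing subcategories and the telescope conjecture -- an algebraic approach, Invent. Math. 139 (2000).

\bibitem{KSt} H. Krause and G. Stevenson, The derived category of the projective line, arXiv:1709.01717.

\bibitem{KS} H. Krause and J. \v{S}\v{t}ov\'i\v{c}ek, The telescope conjecture for hereditary rings via Ext-orthogonal pairs, Adv. Math. 225 (2010).

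\bibitem{KO} S. A. Kuleshov and D. O. Orlov, Exceptional sheaves on del Pezzo surfaces, Russian Acad. Sci. Izv. Math. 44 (1995).

\bibitem{Li} C. Li, A real reduction of the manifold of Bridgeland stability conditions, arXiv:2506.21995.

\bibitem{LZ} C. Li and X. Zhao, Smoothness and Poisson structures of Bridgeland moduli spaces on Poisson surfaces, Math. Z. 291 (2019).

\bibitem{MS} E. Macr\`i and B. Schmidt, Lectures on Bridgeland stability, in: Moduli of curves, Springer (2017).

\bibitem{Mu} S. Mukai, On the moduli space of bundles on K3 surfaces I, in: Vector bundles on algebraic varieties, Oxford Univ. Press (1987).

\bibitem{N} A. Neeman, The chromatic tower for $D(R)$, Topology 31 (1992).

\bibitem{N2} A. Neeman, The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

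\bibitem{P} D. Pirozhkov, Admissible subcategories of del Pezzo surfaces, Adv. Math. 424 (2023).

\end{thebibliography}

\end{document}
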